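\documentclass[12pt,reqno]{amsart}
\usepackage{mathptmx,amssymb}
\usepackage[margin=2.8cm]{geometry}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem*{rem}{Remark}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\Sine}{\mathrm{Sine}_\beta}
\newcommand{\pv}{\operatorname{p.v.}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title[Universality under a one-sided Hessian bound]
{Bulk universality of random matrix ensembles\\ under a one-sided Hessian bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the local level statistics of a real symmetric, complex
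Hermitian or quaternion self-dual random matrix of size $N$ are
universal as soon as the Hessian of its potential is bounded from
above. We assume no invariance, independence, decay of correlations,
convexity or local law. At every fixed energy, all microscopic limits
are mixtures of sine processes. If a limiting density of states exists,
it is the intensity of the sine process at most energies, and at every
regular bulk energy if the global law holds with an error below every
power of $1/\log N$. Given a bound on the local density of levels, the
Hessian may grow as $o(N)$, and this threshold is optimal. The proof
averages the ensemble over the full symmetry group. The Hessian bound
survives this step and makes the force on the eigenvalues monotone.
\end{abstract}
\maketitle

\section{Introduction and overview}\label{sect:intro}

The prediction of Wigner and Dyson, that level correlations on the
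scale of the mean spacing depend only on the symmetry class, is by now
a theorem for two large families of random matrices. One consists of
the invariant ensembles with potential $\Tr v(H)$, which are treated by
orthogonal polynomials \cite{PS,DKMVZ,LL}, local equilibrium \cite{BEY}
or transport \cite{BFG}. The other consists of matrices with
independent entries \cite{Joh,ESY,TV,BEYY}. The theory has been extended
to entries with decaying correlations \cite{AEK,EKS}, to weakly coupled
several-matrix models \cite{FG}, and to Dyson's Brownian motion at times
$N^{-1+\delta}$ \cite{LSY}. Very recently Bourgade and Huang \cite{BH}
showed that the limiting processes are characterized by their loop
equations, and Guionnet, Huang and Wang \cite{GHW} used this to treat
polynomials in Wigner matrices.

Each of these results relies on the particular structure of its
ensemble, usually to obtain precise information on the spectrum at short
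scales. The wish to reach ensembles that are neither Gaussian nor
invariant also motivated the superbosonization formula of Littelmann,
Sommers and Zirnbauer \cite{LSZ}; see \cite{HW} for its precursor and
\cite{MZ} for its later use. That method needs a large symmetry group
and good control of the Fourier transform of the ensemble. Behind all
this work stands a question that refers to no model: which property of
a probability density on matrices forces universal level statistics?

We show that a single inequality suffices. Write the density as
$\exp(-\frac{\beta N}{2}V(H))$, where $V$ is an arbitrary function of
the matrix entries. If the Hessian of $V$ is bounded from above, then
the level statistics are those of the Gaussian ensemble. The result
differs from earlier ones in four respects. (i) The entries may be
dependent in any way, and $V$ need not be invariant, convex, or close to
a solvable model. (ii) No local law is required, and no equation for the
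density of states needs to exist. (iii) The energy is fixed, and the
three Dyson classes are treated at once. (iv) The admissible growth of
the Hessian is determined exactly.

The mechanism is as follows. For spectral purposes any ensemble can be
replaced by its average over the orthogonal, unitary or symplectic
group. The averaged potential cannot be computed, but it obeys the same
upper bound on the Hessian. This has two consequences. First, a slowly
varying shift of the levels costs little, so the microscopic limit is
translation invariant. Second, the external force on the $j$-th level is
essentially a monotone function of $j$. In a translation invariant limit
a monotone force is constant. What remains is the pure logarithmic gas.

Several of our tools are adapted from earlier work. Translation
invariance is obtained by a Mermin--Wagner argument, as in \cite{FP}.
Our bound on the density of levels is a finite-$N$ relative of Biane's
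bound for free convolutions \cite{Biane}. Optimal rigidity was derived
from loop equations in \cite{BMP}. The conditional distributions in
Sect.~\ref{sect:dlr} are of the type found for the sine process in
\cite{DHLM}. Convexity of the gas in its gaps was used to compare gap
statistics in \cite{ESY,BEY} and to prove uniqueness of the free energy
minimizer in \cite{EHL}; our use of the Pr\'ekopa--Leindler inequality
follows Maurey \cite{Maurey}. The last stage of our argument
characterizes the sine process by loop equations, which is the principle
of \cite{BH}; we give a separate proof adapted to our situation. We do
not use the superbosonization formula itself.

The plan is as follows. Sects.~\ref{sect:setting}--\ref{sect:illus}
contain the statements and examples. Sect.~\ref{sect:reduction} carries
out the averaging, and Sect.~\ref{sect:ward} derives the estimates at
finite $N$. In Sect.~\ref{sect:limit} we pass to the microscopic limit
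and remove the force. Sect.~\ref{sect:unique} identifies the limit up to
its intensity, and Sect.~\ref{sect:intensity} computes the intensity.

\subsection{Basic setting}\label{sect:setting}

For $\beta=1,2,4$ consider the real vector space of real symmetric,
complex Hermitian, or quaternion self-dual $N\times N$ matrices $H$.
The eigenvalues are $\lambda_1,\dots,\lambda_N$, with Kramers pairs
counted once. We put $\Tr v(H)=\sum_jv(\lambda_j)$ and
$\|H\|^2=\Tr H^2$. An ensemble is a probability measure
\begin{equation}\label{eq:ensemble}
  \mathrm{const}\times\exp\Big(-\frac{\beta N}{2}V_N(H)\Big)\,dH ,
\end{equation}
where $V_N$ is a real function of class $C^2$. Let $L_N(H)\ge0$ be any
measurable function such that
\begin{equation}\label{eq:hess}
  \frac{d^2}{dt^2}V_N(H+tB)\Big|_{t=0}\le L_N(H)\,\|B\|^2
  \qquad\text{for all }H,B .
\end{equation}
The Gaussian ensemble has $V_N=\frac12\|H\|^2$ and $L_N=1$.

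The global and the local distribution of levels are described by
\[
  \mu_N=\frac1N\sum_j\delta_{\lambda_j},\qquad
  \xi_N^E=\sum_j\delta_{N(\lambda_j-E)} .
\]
Point configurations carry the vague topology. For the Gaussian ensemble,
$\xi_N^0$ converges in law to a stationary ergodic process of intensity
$1/\pi$, the sine process of the given symmetry class \cite{Mehta}. Its
dilate of intensity $\rho>0$ is denoted by $\Sine(\rho)$, and $\Sine(0)$
is the empty configuration. A \emph{mixture of sine processes} is
obtained by first choosing $\rho\in[0,\infty)$ at random and then
sampling $\Sine(\rho)$.

\subsection{Universality theorem}\label{sect:results}

Our main result is the following.

\begin{thm}\label{thm:main}
Suppose that $\sup_N\E L_N^q<\infty$ for every $q$; for instance, $L_N$
may be a constant independent of $N$.
\begin{enumerate}
\item[(a)] For every sequence of energies $E_N$ the processes
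$\xi_N^{E_N}$ are tight, and each of their limits in law is a mixture of
sine processes.
\item[(b)] Suppose that $\mu_N$ converges weakly, in probability, to a
non-random probability measure $\mu$. Then $\mu$ has a bounded density
$\varrho$. For every bounded continuous function $\Psi$ of the
configuration and every bounded interval $J_0$,
\[
  \lim_{N\to\infty}\int_{J_0}\big|\,\E\Psi(\xi_N^E)
  -\E\Psi\big(\Sine(\varrho(E))\big)\big|\,dE=0 .
\]
\item[(c)] Suppose in addition that
$d_N=\sup_x|(\mu_N-\mu)((-\infty,x])|$ satisfies $d_N\log^AN\to0$ in
probability for every $A$. If $\varrho$ is H\"older continuous near $E$
and $\varrho(E)>0$, then $\xi_N^E$ converges in law to
$\Sine(\varrho(E))$.
\end{enumerate}
\end{thm}

Part (a) says that the microscopic limit has no freedom other than its
intensity. Mixtures have to be allowed there, because a mixture of two
Gaussian ensembles of different width satisfies the hypothesis. In (b)
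the absolute value stands inside the energy integral. We shall see that
all moments of the number of points in a bounded set are uniformly
bounded, so the correlation functions converge along with the processes,
in the sense of measures.

The Hessian can be allowed to grow if the density of levels near the
given energy is under control.

\begin{thm}\label{thm:sharp}
Suppose that $\E L_N^2=o(N^2)$ and that, for every $q$,
\begin{equation}\label{eq:D}
  \sup_N\,\sup_{r\ge1}\ \E\big(\xi_N^{E_N}([-r,r])/r\big)^q<\infty .
\end{equation}
Then each limit in law of $\xi_N^{E_N}$ is a mixture of sine processes.
\end{thm}

The condition on $L_N$ cannot be relaxed to $L_N=O(N)$. Indeed, take a
non-zero function $0\le\varphi\in C_c^\infty(\R)$ and let
$V_N=\frac12\|H\|^2+\frac{2}{\beta N}\Tr\varphi(NH)$. Then we may take
$L_N=1+\frac2\beta N\sup\varphi''$, and \eqref{eq:D} holds at $E=0$. The
limit of $\xi_N^0$ is $\Sine(1/\pi)$ reweighted by
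$\exp(-\sum_j\varphi(x_j))$. It has asymptotic density $1/\pi$ almost
surely and differs from $\Sine(1/\pi)$. Hence it is not a mixture of
sine processes.

\subsection{Illustration}\label{sect:illus}

Condition \eqref{eq:hess} with constant $L$ says that the density times
$\exp(\beta NL\|H\|^2/4)$ is log-convex. By H\"older's inequality this
property is preserved by mixtures. It is therefore preserved when one
integrates out other variables or adds an arbitrary independent matrix.
If it holds for a density that is not $C^2$, adding an independent
Gaussian matrix of negligible size restores smoothness.

Theorem \ref{thm:main} thus applies to the following ensembles.
\begin{itemize}
\item Gaussian matrices with arbitrary mean and arbitrary covariance
that is at least $c/N$ as a quadratic form. Correlations need not decay.
\item Matrices whose independent real coordinates $h$ have densities
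proportional to $\exp(-w(\sqrt N h))$ with $w''\le C$, where $w$ may
vary from entry to entry.
\item Any of these, with an arbitrary function of bounded Hessian added
to the potential. Examples are non-Gaussian versions of Wegner's
$n$-orbital model as presented in \cite{LSZ}, on a fixed finite lattice
with all variances positive, at any strength of the non-Gaussian term.
\item Invariant ensembles $V_N=\Tr v(H)$ with $v\in C^2$, $v''$ bounded
and $v(x)\ge cx^2$ at infinity. Here $d_N$ decays as a power of $N$ by
\cite{MM}. So (c) applies, for all three $\beta$, wherever the
equilibrium density is positive and H\"older continuous.
\end{itemize}

For an example of Theorem \ref{thm:sharp}, let $\beta\in\{1,2\}$ and
$H=H_0+D+\sqrt t\,G$. Here $H_0$ is any deterministic matrix, $D$ is
diagonal with i.i.d.\ entries of a fixed bounded density, and $G$ is an
independent Gaussian matrix. Then $L_N=1/t$, and \eqref{eq:D} holds by
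the generalized Minami estimate \cite{CGK}. So only mixtures of sine
processes occur as soon as $Nt\to\infty$, however slowly.

We note the limits of the method. It requires a density on the whole
space of matrices, so it does not cover discrete entries or band
matrices with vanishing variances. It says nothing about the spectral
edge.

\section{Motivation: reduction to an invariant ensemble}
\label{sect:reduction}

Let us see what an ensemble without symmetry looks like from the point
of view of its eigenvalues. Fix $E$, put $x_j=N(\lambda_j-E)$, and label
these points in random order. Set
\[
  \bar L=\E[L_N\mid\lambda_1,\dots,\lambda_N],\qquad
  \eps=\frac{\beta\bar L}{2N} .
\]
The moments of $\bar L$ are at most those of $L_N$.

\begin{lem}\label{lem:reduce}
The vector $x$ has a density
$p(x)=\mathrm{const}\times\ee^{\Phi(x)}\prod_{j<k}|x_j-x_k|^\beta$,
where $\Phi$ is symmetric and $C^2$. With $a_j=\partial_j\Phi$ one has
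\begin{equation}\label{eq:mono}
  \Phi''\ge-\eps\,\mathrm{Id},\qquad
  \frac{a_j-a_k}{x_j-x_k}\ge-\eps\quad(x_j\ne x_k).
\end{equation}
\end{lem}

\begin{proof}
Define an invariant potential $U$ by
\[
  \ee^{-\beta NU(H)/2}=\int\ee^{-\beta NV_N(gHg^{-1})/2}\,dg ,
\]
where $dg$ is Haar measure on $\mathrm{O}_N$, $\mathrm{U}_N$ or
$\mathrm{USp}_{2N}$. The ensembles with potentials $U$ and $V_N$ have the
same eigenvalue distribution. The second derivative of $U$ in a direction
$B$ is the average over $g$, weighted by the integrand, of the second
derivative of $V_N$, minus $\beta N/2$ times a variance. The weighted
average of $L_N$ is $\bar L$. Hence $U''(H)[B,B]\le\bar L\|B\|^2$.

Weyl's integration formula gives the density of $x$, with
$\Phi(x)=-\frac{\beta N}{2}U(\mathrm{diag}(E+x_j/N))$. Taking $H$ and $B$
diagonal gives the first inequality. For the second, take $H$ diagonal
and $B=e_{jk}+e_{kj}$, so that $\|B\|^2=2$. In $H+tB$ the eigenvalues
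$\lambda_j,\lambda_k$ are moved by $\pm t^2/(\lambda_j-\lambda_k)+O(t^4)$.
Therefore
\[
  U''(H)[B,B]=2\,\frac{\partial U/\partial\lambda_j-
  \partial U/\partial\lambda_k}{\lambda_j-\lambda_k}\le2\bar L ,
\]
which is the claim, since $a_j=-\frac\beta2\,\partial U/\partial\lambda_j$.
\end{proof}

The number $a_j$ is the external force on the $j$-th level; it does not
depend on the choice of $E$. In terms of the original ensemble it is
proportional to the conditional mean of
$\langle u_j,\nabla V_N(H)u_j\rangle$, where $u_j$ is the eigenvector. To
close the loop equations one has to know that neighboring levels feel the
same force. The usual route is a form of quantum unique ergodicity, proved
from a local law. Our strategy is to obtain it from \eqref{eq:mono} alone.

\subsection{Notation}

We write $\xi(f)=\int f\,d\xi$, $\|\cdot\|_q$ for the norm of
$L^q(\Prob)$, and $\langle x\rangle=1+|x|$. The divided difference of $f$
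is $f[x,x']=(f(x)-f(x'))/(x-x')$, with $f[x,x]=f'(x)$, and
\[
  B_f(\xi)=\iint|f[x,x']|^2\,\xi(dx)\,\xi(dx') .
\]
We put $\partial_f=\sum_jf(x_j)\partial_j$. A \emph{cylinder function} is
$F=G(\xi(\varphi_1),\dots,\xi(\varphi_m))$ with real
$\varphi_i\in C_c^\infty(\R)$ and a smooth $G$ which, together with its
gradient, grows at most polynomially. For such a function
$\partial_fF=\sum_i\partial_iG\cdot\xi(f\varphi_i')$. Constants $C$ do not
depend on $N$. We write $\xi_N$ for $\xi_N^E$.

\section{Ward identities at finite $N$}\label{sect:ward}

\subsection{Integration by parts}

For a vector field $v$ on $\R^N$ let
\[
  Z(v)=\frac{\operatorname{div}(pv)}{p}=\operatorname{div}v
  +\beta\sum_{j<k}\frac{v_j-v_k}{x_j-x_k}+\sum_ja_jv_j .
\]
Since $p$ is locally Lipschitz, $\E Z(v)=0$ whenever $v$ is $C^1$ with
compact support. For the field $v_j=f(x_j)$ we write
\begin{equation}\label{eq:ZN}
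  Z_N(f)=\frac\beta2\iint f[x,x']\,\xi_N(dx)\xi_N(dx')
  +\Big(1-\frac\beta2\Big)\xi_N(f')+\sum_ja_jf(x_j).
\end{equation}
This random variable has mean zero. The Hessian bound shows that it is
also small.

\begin{lem}\label{lem:ward}
Assume $\E L_N<\infty$. Then
\begin{equation}\label{eq:asq}
  \E\,\frac1N\sum_ja_j^2\le\frac{\beta^2}{2}\,\E L_N .
\end{equation}
Let $f:\R\to\mathbb{C}$ be bounded with all its derivatives, and let $F(x)$
be symmetric, $C^1$, and bounded together with its gradient. Then
\begin{gather}
  \E\big[FZ_N(f)+\partial_fF\big]=0,\label{eq:ibp}\\
  \E|Z_N(f)|^2\le\E\big[\beta B_f(\xi_N)+\eps\,\xi_N(|f|^2)\big].
  \label{eq:bochner}
\end{gather}
\end{lem}

\begin{proof}
Let $\chi(x)$ be a smooth radial cutoff which is $1$ for $|x|\le R$ and
satisfies $|\nabla\chi|\le C/R$. Apply $\E Z(v)=0$ to $v=\chi^2a$. By
\eqref{eq:mono},
\[
  \E\chi^2|a|^2\le\beta N^2\,\E\eps+CR^{-1}(\E\chi^2|a|^2)^{1/2}.
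\]
Letting $R\to\infty$ gives \eqref{eq:asq}. In particular $Z_N(f)\in L^2$,
and \eqref{eq:ibp} follows by taking $v_j=\chi Ff(x_j)$ and $R\to\infty$.

For \eqref{eq:bochner} we may assume that $f$ is real. Direct
differentiation gives
\[
  \partial_fZ_N(f)=Z_N(ff')-\sum_jf'(x_j)^2
  -\beta\sum_{j<k}f[x_j,x_k]^2+\sum_{j,k}\Phi''_{jk}f(x_j)f(x_k).
\]
The right side is at least $Z_N(ff')-\beta B_f-\eps\xi_N(f^2)$. The choice
$v_j=\chi^2Z_N(f)f(x_j)$ yields
\[
  \E\chi^2Z_N(f)^2=-\E\chi^2\partial_fZ_N(f)
  -2\,\E\chi Z_N(f)\partial_f\chi .
\]
Insert the lower bound, let $R\to\infty$, and use $\E Z_N(ff')=0$.
\end{proof}

For $f_z(x)=(x-z)^{-1}$ with $y=\im z\ne0$, put $S(z)=\xi_N(f_z)$ and
$T(z)=\sum_ja_jf_z(x_j)$. Then
\begin{equation}\label{eq:loop}
  Z_N(f_z)=-\frac\beta2S^2+\Big(\frac\beta2-1\Big)S'+T,\qquad
  B_{f_z}=\Big(\frac{\im S}{y}\Big)^2,\qquad |S'|\le\frac{\im S}{y}.
\end{equation}

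\subsection{The density of levels}

We now verify \eqref{eq:D} in the situation of Theorem \ref{thm:main}.

\begin{prop}\label{prop:density}
If $\sup_N\E L_N^q<\infty$ for all $q$, then $\|\im S(z)\|_q\le C_q$ for
all $q$, uniformly in $N$, $E$ and $\im z\ge1$. In particular
$\|\xi_N^E([-r,r])\|_q\le2C_qr$ for $r\ge1$.
\end{prop}

\begin{proof}
Let $I=\im S$ and $w_j=|x_j-z|^{-2}$, so that $\sum_jw_j=I/y$.
Symmetrizing a double sum and using \eqref{eq:mono}, we find
\[
  \im(T\bar S)=-\frac y2\sum_{j,k}(a_j-a_k)(x_j-x_k)w_jw_k
  \le\frac{\eps y}{2}\sum_{j,k}(x_j-x_k)^2w_jw_k .
\]
The last sum equals $2NI/y-2|S|^2$. Hence
$\im(T\bar S)\le\eps NI=\frac\beta2\bar LI$.

Apply \eqref{eq:ibp} with $f=f_z$ and $F=\bar SI^{q-1}$, for an integer
$q\ge2$. Both $|\partial_fS|$ and $|\partial_f\bar S|$ are at most
$\sum_j|x_j-z|^{-3}\le I/y^2$, so $|\partial_fF|\le q|S|I^{q-1}/y^2$.
Taking imaginary parts and using \eqref{eq:loop} gives
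\[
  \frac\beta2\,\E|S|^2I^q\le\E\Big[\frac\beta2\bar LI^q
  +\frac{|S|I^q}{y}+\frac{q|S|I^{q-1}}{y^2}\Big].
\]
By Young's inequality the factors $|S|$ can be absorbed on the left. For
$y\ge1$ we get
\[
  \E I^{q+2}\le\E|S|^2I^q\le C_q\,\E\big[(\bar L+1)I^q+I^{q-2}\big].
\]
Since $I\le N$, all terms are finite, and H\"older's inequality bounds
$\E I^{q+2}$. Finally, $\xi_N([-r,r])\le2r\im S(\ii r)$.
\end{proof}

So Theorem \ref{thm:main}(a) is a special case of Theorem
\ref{thm:sharp}, to which we now turn.

\section{The microscopic limit}\label{sect:limit}

In this section and the next we assume the hypotheses of Theorem
\ref{thm:sharp}. Thus $\|\eps\|_2\to0$, and \eqref{eq:D} holds. We pass to
a subsequence along which $\xi_N$ converges in law to a process $\xi$.
The limit also satisfies \eqref{eq:D}; at this stage it could have
multiple points.

By \eqref{eq:D}, cylinder functions are bounded in every $L^q$, and
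$\E\sum_{|x_j|>R}x_j^{-2}\le C/R$ uniformly in $N$. It follows that for
$f\in C_c^\infty(\R)$ the right side of \eqref{eq:bochner} converges to
$\beta\,\E B_f(\xi)$.

\subsection{Translation invariance}

\begin{prop}\label{prop:stat}
The process $\xi$ is stationary.
\end{prop}

\begin{proof}
Let $F$ be a bounded cylinder function whose test functions are supported
in $[-r_0,r_0]$, where $r_0\ge1$. Choose an even $\chi\in C_c^\infty(-2,2)$
equal to $1$ on $[-1,1]$, and let
\[
  f(x)=\frac1M\sum_{i=1}^M\chi\big(x/(2^ir_0)\big).
\]
Then $\partial_fF=\partial_1F$, where the subscript $1$ now denotes the
constant function. Lemma \ref{lem:ward} gives, in the limit,
\[
  |\E\,\partial_1F(\xi)|^2\le\beta\,\sup|F|^2\,\E B_f(\xi).
\]
We have $|f'(x)|\le C/(M|x|)$. Hence, if $\langle x\rangle\in[2^i,2^{i+1})$
and $\langle x'\rangle\in[2^{i+k},2^{i+k+1})$ with $k\ge0$, then
$|f[x,x']|\le CM^{-1}(1+k)2^{-i-k}$. For given $k$ the divided difference
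vanishes for all but $M+k+C$ values of $i$. By \eqref{eq:D},
\[
  \E B_f\le\frac{C}{M^2}\sum_{k\ge0}(M+k+C)(1+k)^22^{-k}\le\frac CM .
\]
Letting $M\to\infty$ gives $\E\,\partial_1F=0$. This applies to all
translates of $F$, so their expectations coincide.
\end{proof}

By the ergodic theorem, $\xi((0,r])/r$ and $\xi((-r,0])/r$ converge almost
surely to the same invariant random variable $\rho$, which has all
moments. Since $\E[\xi((0,1]);\rho=0]=\E[\rho;\rho=0]=0$, the
configuration is empty on the event $\{\rho=0\}$.

\subsection{The force becomes constant}

The interaction with distant levels in \eqref{eq:ZN} does not converge
absolutely, so we subtract a counterterm. With $h(x)=x/(1+x^2)$ put
\begin{gather*}
  K_f(x,x')=f[x,x']+f(x)h(x')+f(x')h(x),\\
  A_f(\xi)=\frac\beta2\iint K_f\,d\xi\,d\xi+\Big(1-\frac\beta2\Big)\xi(f').
\end{gather*}
If $|f(x)|+\langle x\rangle|f'(x)|\le C\langle x\rangle^{-2}$, then
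\begin{equation}\label{eq:kernel}
  |K_f(x,x')|\le\frac{C'}{\langle x\rangle\langle x'\rangle^2},\qquad
  |f[x,x']|\le\frac{C'}{\langle x\rangle^2\langle x'\rangle}
  \qquad(|x|\le|x'|).
\end{equation}
So $A_f(\xi)$ converges absolutely. In terms of $c_j=a_j-\beta\xi_N(h)$,
equation \eqref{eq:ZN} reads
\begin{equation}\label{eq:ZA}
  Z_N(f)=A_f(\xi_N)+\sum_jc_jf(x_j).
\end{equation}

\begin{prop}\label{prop:limitward}
There is a real random variable $c$, defined jointly with $\xi$ and equal
to zero on $\{\rho=0\}$, such that $Z(f):=A_f(\xi)+c\,\xi(f)$ satisfies
\begin{equation}\label{eq:limitward}
  \E\big[FZ(f)+\partial_fF\big]=0,\qquad
  \E|Z(f)|^2\le\beta\,\E B_f(\xi)
\end{equation}
for all $f\in C_c^\infty(\R)$ and all cylinder functions $F$.
\end{prop}

\begin{proof}
Let $c^{(N)}$ be the value of $c_j$ at the point nearest to the origin.
Passing to a subsequence and using Skorokhod's representation, we may
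assume that $(\xi_N,c^{(N)})\to(\xi,c)$ almost surely, with
$c\in[-\infty,\infty]$. By \eqref{eq:D}, $A_f(\xi_N)\to A_f(\xi)$ in
probability. On $\{\rho=0\}$ the support of $f$ is eventually free of
points, so $Z_N(f)=0$ eventually. We redefine $c=0$ there. From now on we
work on $\{\rho>0\}$.

Take a smooth $\chi\ge0$ supported in $[1,2]$ with integral $1$, and let
$f^\pm(x)=\chi(\pm x/r)$. Consider the weighted averages
\[
  c^\pm=\frac{\sum_jc_jf^\pm(x_j)}{\xi_N(f^\pm)}
  =\frac{Z_N(f^\pm)-A_{f^\pm}(\xi_N)}{\xi_N(f^\pm)} .
\]
The denominators are positive with probability tending to one as first
$N\to\infty$ and then $r\to\infty$. By \eqref{eq:mono},
\begin{equation}\label{eq:sandwich}
  c^--3\eps r\le c_j\le c^++3\eps r\qquad\text{whenever }|x_j|\le r .
\end{equation}
We claim that $c^+-c^-\to0$ in probability in the same iterated limit.

By \eqref{eq:D}, $\E B_{f^\pm}\le C$ uniformly in $r$, while
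$\xi(f^\pm)/r\to\rho$. So \eqref{eq:bochner} shows that the terms
$Z_N(f^\pm)/\xi_N(f^\pm)$ tend to zero. It remains to consider
\begin{equation}\label{eq:difference}
  \frac{A_{f^+}(\xi)}{\xi(f^+)}-\frac{A_{f^-}(\xi)}{\xi(f^-)} .
\end{equation}
This difference does not change if $h(x)$ is replaced by $h(x/r)/r$. Let
$\xi^{(r)}=r^{-1}\sum_j\delta_{x_j/r}$. After the replacement, the first
quotient equals
\[
  \frac{\beta}{2\,\xi^{(r)}(\chi)}\iint K_\chi\,d\xi^{(r)}d\xi^{(r)}+O(1/r).
\]
Almost surely $\xi^{(r)}$ converges vaguely to $\rho\,dx$, and
$\xi^{(r)}([-t,t])/t$ is bounded for $r,t\ge1$. So the double integral
tends to $\rho^2\iint K_\chi\,dx\,dx'$. This vanishes, as one sees by
integrating over $[-t,t]^2$ and letting $t\to\infty$. The second quotient
is treated in the same way. Thus \eqref{eq:difference} tends to zero,
which proves the claim.

For fixed $r$ the $c^\pm$ are bounded in probability on the event
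$\{\xi(f^+)\xi(f^-)>0\}$. Therefore \eqref{eq:sandwich} shows that $c$ is
finite and that $\max_{|x_j|\le r_0}|c_j-c|\to0$ in probability for each
$r_0$. By \eqref{eq:ZA}, $Z_N(f)\to Z(f)$ in probability. Now
\eqref{eq:limitward} follows from Lemma \ref{lem:ward}, by uniform
integrability and Fatou's lemma.
\end{proof}

\subsection{Rigidity}

For non-real $z$ and real $t$ define
\[
  s(z)=\int\Big(\frac1{x-z}-h(x)\Big)\xi(dx)-\frac c\beta,\qquad
  D(t)=\begin{cases}\xi((0,t])-\rho t,&t\ge0,\\
  -\xi((t,0])-\rho t,&t<0.\end{cases}
\]
Put $\omega(t)=t^{1/8}$ for $t\le1$ and $\omega(t)=1+\log t$ for $t\ge1$.
Principal values at infinity are limits over the intervals $[-t,t]$.

\begin{prop}\label{prop:rigid}
With constants depending only on those in \eqref{eq:D},
\begin{gather}
  \|s(z)^2+\pi^2\rho^2\|_2\le C/\im z\qquad(\im z\ge1),\label{eq:local}\\
  \|\rho\,(D(t)-D(t'))\|_2\le C\omega(|t-t'|).\label{eq:disc}
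\end{gather}
Moreover $s(z)=\pv\int\xi(dx)/(x-z)$ almost surely.
\end{prop}

\begin{proof}
Let $f=f_z-f_w$. Cut $f$ off smoothly at scale $R$ and let $R\to\infty$.
By \eqref{eq:kernel} and Fatou's lemma, the inequality in
\eqref{eq:limitward} holds for $f$. The computation that gave
\eqref{eq:loop} shows that
\[
  Z(f)=-\frac\beta2\big(s(z)^2-s(w)^2\big)
  +\Big(\frac\beta2-1\Big)\big(s'(z)-s'(w)\big).
\]
(Verify this for the restriction of $\xi$ to $[-R,R]$, and let
$R\to\infty$.) By stationarity, $\im s(z)$ is bounded in $L^2$ for
$|\im z|\ge1$. The last two relations in \eqref{eq:loop} therefore give
\[
  \|s(z)^2-s(w)^2\|_2\le\frac{C}{|\im z|}+\frac{C}{|\im w|}
  \qquad(|\im z|,|\im w|\ge1).
\]
Hence there is a random variable $\ell$ with
$\|s(z)^2-\ell\|_2\le C/|\im z|$. It is real, since
$s(\bar z)=\overline{s(z)}$. As $y\to\infty$ we have
$\im s(\ii y)\to\pi\rho$ by the ergodic theorem, and
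$\re s(\ii y)\im s(\ii y)\to0$ in probability. So $\re s(\ii y)\to0$ on
$\{\rho>0\}$, while $s=0$ on $\{\rho=0\}$. Thus $\ell=-\pi^2\rho^2$, which
proves \eqref{eq:local}. Because $|s+\ii\pi\rho|\ge\im s+\pi\rho$, it
follows that
\begin{equation}\label{eq:local2}
  \|\rho\,(s(z)-\ii\pi\rho)\|_2\le\frac{C}{\im z},\qquad
  \|\im s(z)-\pi\rho\|_4^2\le\frac{C}{\im z}.
\end{equation}

By stationarity it suffices to prove \eqref{eq:disc} for $t'=0<t$. For
$t\le2$, the Cauchy--Schwarz inequality gives
\[
  \E\,\xi((0,t])^4\le C\,\Prob\big(\xi((0,t])\ge1\big)^{1/2}\le Ct^{1/2},
\]
which is enough. For $t>2$, integrate $s-\ii\pi\rho$ from $\ii$ to
$t+\ii$ along the polygon through $\ii t$ and $t+\ii t$. By
\eqref{eq:local2},
\[
  \Big\|\rho\int_0^t\big(\im s(x+\ii)-\pi\rho\big)dx\Big\|_2\le C\log t .
\]
The integral of $\im s$ is $\xi(g)$ with
$g(x')=\int_0^t(1+(x-x')^2)^{-1}dx$. If $d$ is the distance from $x'$ to
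$\{0,t\}$, then
$|g-\pi1_{(0,t]}|\le C\min(\langle d\rangle^{-1},t\langle d\rangle^{-2})$.
So $\|\xi(g)-\pi\xi((0,t])\|_4\le C\log t$, and \eqref{eq:disc} follows.

Finally, on $\{\rho>0\}$ integration by parts and \eqref{eq:disc} show
that, for $\im z>0$,
\[
  \pv\int\frac{\xi(dx)}{x-z}=\ii\pi\rho+\int\frac{D(t)\,dt}{(t-z)^2}.
\]
This function differs from $s(z)$ by a constant. Both tend to $\ii\pi\rho$
in probability as $z=\ii y\to\ii\infty$, so the constant is zero.
\end{proof}

\subsection{Conditional distributions}\label{sect:dlr}

We next convert \eqref{eq:limitward} into a Gibbs property. Multiple
points have to be excluded first.

\begin{lem}\label{lem:simple}
The process $\xi$ has no multiple points.
\end{lem}

\begin{proof}
Let $m_x$ be the multiplicity of the point $x$. For real
$\varphi\in C_c^\infty$ apply \eqref{eq:limitward} with
$f(x)=\varphi(x)\ee^{\ii tx}/(\ii t)$ and $F=\xi(\varphi\,\ee^{-\ii tx})$,
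and let $t\to\infty$. Then $\partial_fF\to-\sum_xm_x\varphi(x)^2$ in $L^1$.

Off the diagonal $K_f$ tends to zero, and it is dominated by a kernel as
in \eqref{eq:kernel}, uniformly in $t\ge1$. Also $c\,\xi(f)\to0$ in $L^2$,
because $c\,\xi(\varphi_0)=Z(\varphi_0)-A_{\varphi_0}$ is in $L^2$ for any
test function $\varphi_0\ge|\varphi|$. Thus, in $L^2$,
\[
  Z(f)=\sum_x\Big(m_x+\frac\beta2m_x(m_x-1)\Big)\varphi(x)\ee^{\ii tx}+o(1).
\]
Multiply by $F$ and average over $t\in[t_0,2t_0]$ with $t_0\to\infty$. The
terms with two distinct points drop out, and we obtain
\[
  \E\sum_x\varphi(x)^2m_x(m_x-1)\Big(1+\frac\beta2m_x\Big)=0 .\qedhere
\]
\end{proof}

The last assertion of Proposition \ref{prop:rigid} says that
$c=-\beta\pv\xi(h)$. Together with Lemma \ref{lem:simple} this gives
\begin{equation}\label{eq:Zfinal}
  Z(f)=\sum_j\Big(f'(x_j)+\beta f(x_j)\,\pv\sum_{k\ne j}
  \frac1{x_j-x_k}\Big).
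\end{equation}
Fix $R>0$. Almost surely there is no point at $0$ or $R$. Let
$n=\xi((0,R))$, and let $\mathcal{F}_R$ be the $\sigma$-field generated by
$n$ and the configuration outside $(0,R)$. Define an
$\mathcal{F}_R$-measurable function $W$ on $[0,R]$, up to a constant, by
\[
  W'(x)=\beta\,\pv\int_{\R\setminus(0,R)}\frac{\xi(dt)}{t-x}.
\]

\begin{prop}\label{prop:dlr}
Given $\mathcal{F}_R$, the points $0<x_1<\dots<x_n<R$ have a density
proportional to $\prod_{j<k}(x_k-x_j)^\beta\prod_j\ee^{-W(x_j)}$.
\end{prop}

\begin{proof}
Let $f$ be supported in $(0,R)$. A cylinder function whose test functions
are constant near the support of $f$ is annihilated by $\partial_f$. Such
functions generate a $\sigma$-field containing $\mathcal{F}_R$. By a
monotone class argument, the identity in \eqref{eq:limitward} therefore
holds conditionally on $\mathcal{F}_R$, simultaneously for any countable
family of pairs $(f,F)$.

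Fix a point of the open simplex, and choose disjointly supported test
functions $\varphi_j$ equal to $1$ near its coordinates. Every smooth
function supported in a small neighborhood of that point is the
restriction of a cylinder function to $n$-point configurations; the
coordinates are given by $\xi(x\varphi_j)$. On this neighborhood
$\partial_{\varphi_j}=\partial_j$. By \eqref{eq:Zfinal}, $Z(\varphi_j)$ is
the $j$-th logarithmic derivative of the stated density. So the
conditional law, divided by that density, has distributional gradient
zero. The simplex is connected, and by Lemma \ref{lem:simple} it carries
all the mass.
\end{proof}

\section{Identification of the limit}\label{sect:unique}

We shall compare the conditional law of Proposition \ref{prop:dlr} with a
measure that depends only on $n$ and $\beta$. Fix $k\ge1$ and
$\psi\in C_c^\infty((0,\infty)^k)$. For $0<u_1<\dots<u_n<1$ put
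\[
  \Gamma_n(u)=\frac1n\sum_{j=1}^{n-k}
  \psi\big(n(u_{j+1}-u_j),\dots,n(u_{j+k}-u_{j+k-1})\big).
\]

\subsection{A log-concave reference measure}

Let $\mathcal{R}_n$ be the convex set of all such $u$ with
$|u_j-j/n|\le n^{-1/4}$ for every $j$. Let $\nu_n$ be the probability
measure on $\mathcal{R}_n$ with density proportional to
$\ee^{-\mathcal{H}}$, where
\[
  \mathcal{H}(u)=-\beta\sum_{j<l}\log(u_l-u_j)+\beta n\sum_jq(u_j),\qquad
  q(u)=u\log u+(1-u)\log(1-u).
\]
Let $\gamma_n$ be a median of $\Gamma_n$ under $\nu_n$.

\begin{lem}\label{lem:conc}
There is $b=b(\psi)>0$ such that
$\nu_n(|\Gamma_n-\gamma_n|\ge\theta)\le4\ee^{-b\theta^2n}$ for all
$\theta>0$.
\end{lem}

\begin{proof}
Every term of $\mathcal{H}$ is convex. Let $g_j$ and $g_j'$ be the gaps of
$u$ and $u'$. Keeping only nearest neighbors, we get
\[
  \frac{\mathcal{H}(u)+\mathcal{H}(u')}{2}-\mathcal{H}\Big(\frac{u+u'}2\Big)
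  \ge\beta\sum_j\log\cosh\Big(\frac12\log\frac{g_j}{g_j'}\Big).
\]
The $j$-th term is at least a constant times $\min(1,|\log(g_j/g_j')|)^2$.
The function $\psi$ is bounded and Lipschitz in the logarithms of its
arguments. So by the Cauchy--Schwarz inequality the right side is at least
$\frac b2n(\Gamma_n(u)-\Gamma_n(u'))^2$.

The Pr\'ekopa--Leindler inequality \cite{Gardner} states that non-negative
functions with $F_0(\frac{u+u'}2)^2\ge F_1(u)F_2(u')$ satisfy
$(\int F_0)^2\ge\int F_1\int F_2$. Let $X_1,X_2\subset\mathcal{R}_n$ be
sets on which the values of $\Gamma_n$ are at least $\theta$ apart. Take
$F_i=\ee^{-\mathcal{H}}1_{X_i}$ for $i=1,2$ and
$F_0=\ee^{-\mathcal{H}-b\theta^2n/2}1_{\mathcal{R}_n}$. This gives
$\nu_n(X_1)\nu_n(X_2)\le\ee^{-b\theta^2n}$. Now choose
$X_1=\{\Gamma_n\le\gamma_n\}$ and $X_2=\{\Gamma_n\ge\gamma_n+\theta\}$, and
argue likewise for the lower tail.
\end{proof}

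\subsection{Comparison with the reference measure}

Let $x_1<x_2<\cdots$ be the positive points of $\xi$. As before
$n=n(R)=\xi((0,R))$, and we put $u_j=x_j/R$ for $j\le n$.

\begin{lem}\label{lem:compare}
On $\{\rho>0\}$, $\Gamma_n(u)-\gamma_n\to0$ in probability as $R\to\infty$.
\end{lem}

\begin{proof}
First, $u\in\mathcal{R}_n$ with probability tending to one. Indeed,
$|j-nu_j|\le2\sup_{0\le t\le R}|D(t)|$. Applying \eqref{eq:disc} at the
integers, and monotonicity of the counting function in between, gives
$\|\rho\sup_{0\le t\le R}|D(t)|\,\|_2\le C\sqrt R\log R$. Moreover
$n/R\to\rho$.

Next put $Q(x)=\beta n\,q(x/R)$. Integrating by parts in the definition of
$W'$, we find for $0<x<R$ that
\[
  \frac{(W-Q)'(x)}{\beta}=\int_{-\infty}^0\frac{D(t)\,dt}{(t-x)^2}
  +\int_R^\infty\frac{D(t)-D(R)}{(t-x)^2}\,dt
  -\frac{D(R)}{R}\log\frac{x}{R-x}.
\]
We have $\int_0^\infty\omega(t)(t+d)^{-2}dt\le C\omega(d)/d$. So
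\eqref{eq:disc} gives
\[
  \E\,\rho\int_0^R|(W-Q)'(x)|\,dx\le C\log^2R .
\]
Hence the $\mathcal{F}_R$-measurable event
\[
  \Omega_R=\Big\{n\ge R^{15/16},\ \int_0^R|(W-Q)'|\,dx\le R^{1/8}\Big\}
\]
has probability tending to one on $\{\rho>0\}$.

By Proposition \ref{prop:dlr}, the law of $u$ given $\mathcal{F}_R$ and
$\{u\in\mathcal{R}_n\}$ is proportional to $\ee^{-Y}\nu_n$, where
\[
  Y=\sum_{j\le n}(W-Q)(x_j)-\frac nR\int_0^R(W-Q)\,dx
   =-\int_0^R\Big(\xi((0,x])-\frac{nx}{R}\Big)(W-Q)'(x)\,dx .
\]
On $\mathcal{R}_n$ the bracket is at most $n^{3/4}+1$ in absolute value.
So on $\Omega_R$ we have $\sup_{\mathcal{R}_n}|Y|\le2n^{3/4+2/15}=o(n)$.
By Lemma \ref{lem:conc}, the conditional probability of
$|\Gamma_n-\gamma_n|\ge\theta$ is then at most $4\ee^{o(n)-b\theta^2n}$.
\end{proof}

\subsection{Proof of Theorems \ref{thm:sharp} and \ref{thm:main}(a)}

Let $g_j=x_{j+1}-x_j$. We use the ergodic theorem and the elements of Palm
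theory for stationary point processes \cite{DV}. On $\{\rho>0\}$ the limit
\[
  \Gamma(\xi)=\lim_{M\to\infty}\frac1M\sum_{j=1}^M
  \psi(\rho g_j,\dots,\rho g_{j+k-1})
\]
exists almost surely. It is the Palm expectation of the summand in the
ergodic component of $\xi$. In the same way the fraction of gaps below
$\delta$ has a limit, and by Lemma \ref{lem:simple} this limit tends to
zero with $\delta$.

Since $n/R\to\rho$, we have $\Gamma_n(u)\to\Gamma(\xi)$. Lemma
\ref{lem:compare} thus says that $\gamma_{n(R)}\to\Gamma(\xi)$ in
probability on $\{\rho>0\}$. Fix $\theta>0$, and call an integer $j$
\emph{bad} for $\xi$ if $|\gamma_j-\Gamma(\xi)|>\theta$. By Fubini's
theorem, the set of $R\le t$ for which $n(R)$ is bad has length $o(t)$ in
probability. Now $n(R)=j$ on an interval of length $g_j$, and
$x_M/M\to1/\rho$. Consequently
\[
  \frac1M\sum_{j\le M,\ j\text{ bad}}g_j\longrightarrow0
\]
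in probability. As small gaps are rare, the fraction of bad $j\le M$ also
tends to zero in probability.

The sequence $\gamma_j$ does not depend on the ensemble. Apply the
preceding argument also to an independent copy $\xi'$ of $\Sine(1/\pi)$,
which is the limit of the Gaussian ensemble. With probability tending to
one on $\{\rho>0\}$, some $j\le M$ is bad for neither $\xi$ nor $\xi'$. So
$|\Gamma(\xi)-\Gamma(\xi')|\le2\theta$ almost surely on that event, for
every $\theta>0$. Hence $\Gamma(\xi)$ equals the corresponding Palm
expectation of the sine process.

Let $\psi$ run through a countable determining family, for all $k$. We
conclude that almost every ergodic component of $\xi$ with $\rho>0$ has
the Palm distribution of $\Sine(\rho)$. A stationary process that is almost
surely non-empty is determined by its Palm distribution. The components
with $\rho=0$ are empty. Thus, conditionally on $\rho$, the process $\xi$
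is $\Sine(\rho)$. This proves Theorem \ref{thm:sharp}. Theorem
\ref{thm:main}(a) follows by Proposition \ref{prop:density}. \qed

\section{The intensity}\label{sect:intensity}

We return to the hypothesis of Theorem \ref{thm:main}. Let
\[
  \rho_N(E,\eta)=\frac1\pi\im\int\frac{\mu_N(d\lambda)}{\lambda-E-\ii\eta},
\]
so that $\pi\rho_N(E,y/N)=\im S(\ii y)$. For $\Psi$ bounded and continuous,
the function $\Theta(\rho)=\E\Psi(\Sine(\rho))$ is bounded and continuous
on $[0,\infty)$. What has been proved so far can be stated at finite $N$.

\begin{lem}\label{lem:uniform}
One has
\[
  \lim_{y\to\infty}\limsup_{N\to\infty}\,\sup_E
  \big|\E\Psi(\xi_N^E)-\E\,\Theta(\rho_N(E,y/N))\big|=0 .
\]
\end{lem}

\begin{proof}
Fix $y$. Choose energies $E_N$ and a subsequence that realize the
$\limsup$, and along which $\xi_N^{E_N}$ converges to some $\xi$. The
difference tends to $|\E\Theta(\rho)-\E\Theta(\im s(\ii y)/\pi)|$. The
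constants in Proposition \ref{prop:density} do not depend on the energy.
So $\|\rho\|_2\le C$ and the bound \eqref{eq:local2} hold uniformly over
all such limits, and the claim follows.
\end{proof}

\subsection{Change of scale}

It remains to compare the density at the scale $y/N$ with the density at
a much larger scale $\eta$. The difference is governed by the variation of
the force.

\begin{lem}\label{lem:scale}
Let $1\le y\le N\eta\le N$, and let $a_*$ be any real random variable.
Then $|\rho_N(E,y/N)-\rho_N(E,\eta)|^2\le\Xi+\mathcal{E}$, where
$\E|\mathcal{E}|\le C/y$ and
\[
  \Xi=\frac1N\sum_j\frac{\eta\,|a_j-a_*|}
  {|\lambda_j-E-\ii y/N|\,|\lambda_j-E-\ii\eta|}.
\]
\end{lem}

\begin{proof}
Put $\sigma=S-a_*/\beta$. Completing the square in \eqref{eq:loop} gives
\[
  \frac\beta2\sigma(z)^2=\frac{a_*^2}{2\beta}+\sum_j\frac{a_j-a_*}{x_j-z}
  +\Big(\frac\beta2-1\Big)S'(z)-Z_N(f_z).
\]
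By \eqref{eq:bochner} and Proposition \ref{prop:density}, the last two
terms have $L^2$ norm at most $C/\im z$ for $1\le\im z\le N$. Subtract the
equations at $z=\ii y$ and $z=\ii N\eta$. Then use
$|\im\sigma-\im\sigma'|^2\le|\sigma^2-\sigma'^2|$, which holds for any two
points $\sigma,\sigma'$ of the upper half-plane.
\end{proof}

We write $\bar a=N^{-1}\sum_j|a_j|$. By \eqref{eq:asq} this is bounded in
probability.

\subsection{Proof of Theorem \ref{thm:main}(b)}

Proposition \ref{prop:density} gives $\E\mu_N([E-\eta,E+\eta])\le C\eta$
for $\eta\ge1/N$. So $\mu$ has a bounded density $\varrho$. By Lemma
\ref{lem:uniform} it suffices to show that $\rho_N(E,y/N)\to\varrho(E)$ in
measure with respect to $\Prob\otimes dE$ on $J_0$, as $N\to\infty$ and
then $y\to\infty$.

Given $\delta\in(0,1/2)$, choose $J=[J_-,J_+]$ such that $\mu$ has mass
$\delta$ on each side of $J$. The integrals of $\varrho$ and of
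$\rho_N(\cdot,y/N)$ over $\R\setminus J$ are $2\delta$ and $2\delta+o(1)$.
Since $\delta$ is arbitrary, it is enough to prove convergence in measure
on $J$.

Let $a(\lambda)$ be the piecewise linear function with $a(\lambda_j)=a_j$.
By \eqref{eq:mono}, $a(\lambda)+\frac\beta2\bar L\lambda$ is non-decreasing.
Choose $A$ so that $[-A,J_-]$ and $[J_+,A]$ both have $\mu$-mass above
$\delta/2$. With probability tending to one each contains at least
$\delta N/2$ eigenvalues. Averaging over these eigenvalues gives
$\sup_J|a|\le2\bar a/\delta+\beta A\bar L$. Hence the total variation of
$a$ on $J$ is bounded in probability. By the weak-type Hardy--Littlewood
inequality, the function
\[
  \mathcal{M}(E)=\sup_{\lambda\in J\setminus\{E\}}
  \frac{|a(\lambda)-a(E)|}{|\lambda-E|}
\]
is bounded in measure with respect to $\Prob\otimes dE$ on $J$, as
$N\to\infty$.

Apply Lemma \ref{lem:scale} with $a_*=a(E)$. Separating the eigenvalues
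inside and outside $J$, we obtain
\[
  \Xi\le\mathcal{M}(E)\int\min\Big(1,\frac{\eta}{|\lambda-E|}\Big)
  \mu_N(d\lambda)
  +\frac{\eta\,(\bar a+|a(E)|)}{\operatorname{dist}(E,\partial J)^2}.
\]
The right side does not depend on $y$, and it tends to zero in measure as
$N\to\infty$ and then $\eta\to0$. In the same limit
$\rho_N(E,\eta)\to\varrho(E)$ in measure. Letting $y\to\infty$ disposes of
$\mathcal{E}$. \qed

\subsection{Proof of Theorem \ref{thm:main}(c)}

Let $\alpha\in(0,1)$ be a H\"older exponent of $\varrho$ near $E$. By the
Plemelj--Privalov theorem, the function
$P(\lambda)=\pv\int\mu(d\lambda')/(\lambda-\lambda')$ is $\alpha$-H\"older
near $E$ as well. Put
\[
  \eta_0=(\log N)^{-2/\alpha},\qquad \eta=\eta_0^3,\qquad a_*=-\beta P(E).
\]
All error terms below are understood in probability.

Take $f^\pm$ as in the proof of Proposition \ref{prop:limitward}, with
$r=N\eta_0$, and let $\varphi^\pm(\lambda)=f^\pm(N(\lambda-E))$. Then
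$\mu_N(\varphi^\pm)=\eta_0\varrho(E)(1+o(1))$. By \eqref{eq:bochner} and
Proposition \ref{prop:density}, $Z_N(f^\pm)$ and $\xi_N((f^\pm)')$ are
$O(1)$. So \eqref{eq:ZN} gives
\[
  a^\pm:=\frac{\sum_ja_j\varphi^\pm(\lambda_j)}{\sum_j\varphi^\pm(\lambda_j)}
  =-\frac{\beta}{2\mu_N(\varphi^\pm)}\iint\varphi^\pm[\lambda,\lambda']\,
  \mu_N(d\lambda)\mu_N(d\lambda')+O\Big(\frac1{N\eta_0}\Big).
\]
The divided difference has total variation $O(1/\eta_0)$ in each variable.
Replacing $\mu_N$ by $\mu$ therefore changes the right side by
$O(d_N/\eta_0^2)$. The double integral with respect to $\mu$ equals
$2\mu(\varphi^\pm P)$. Thus $a^\pm=a_*+O(\eta_0^\alpha)$. By
\eqref{eq:mono}, as in \eqref{eq:sandwich},
\[
  \max_{|\lambda_j-E|\le\eta_0}|a_j-a_*|=O(\eta_0^\alpha+\bar L\eta_0)
  =O(\log^{-2}N).
\]

Now we apply Lemma \ref{lem:scale}. By Proposition \ref{prop:density}, the
sum of $N^{-1}|\lambda_j-E-\ii y/N|^{-1}$ over $|\lambda_j-E|\le\eta_0$ is
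$O(\log N)$. These eigenvalues therefore contribute $O(1/\log N)$ to $\Xi$.
The others contribute at most $\eta\eta_0^{-2}(\bar a+|a_*|)=O(\eta_0)$.
Hence $\Xi\to0$. Moreover, $\rho_N(E,\eta)$ differs by $O(d_N/\eta)$ from
the Poisson integral of $\mu$ at $E+\ii\eta$, and so it tends to
$\varrho(E)$. We conclude that $\rho_N(E,y/N)\to\varrho(E)$ in probability,
as $N\to\infty$ and then $y\to\infty$. Lemma \ref{lem:uniform} completes
the proof. \qed

\begin{rem}
The last argument shows why no local law has to be assumed. The force is
monotone up to a small error, so its oscillation on a short interval is
controlled by its oscillation on a long one. Information at the scale of
an inverse power of $\log N$ thereby propagates down to the level spacing.
\end{rem}

\end{document}
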